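\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmks}[thm]{Remarks}
\newtheorem{nota}[thm]{Notation}
\numberwithin{thm}{section} \numberwithin{equation}{section}

\newcommand{\sB}{{\mathcal B}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sS}{{\mathcal S}}
\newcommand{\sU}{{\mathcal U}}
\newcommand{\sZ}{{\mathcal Z}}
\newcommand{\Spec}{{\rm Spec}}
\newcommand{\ord}{{\rm ord}}
\newcommand{\dlog}{d\log}
\def\wt#1{\widetilde {#1}}

\begin{document}

\title[Finite generation of upper cluster algebras]{Finite generation and singularities of upper cluster algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract} We prove that an upper cluster algebra of full rank in characteristic zero is finitely generated if and only if
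it has an element whose Newton polytope contains the origin in its interior. This answers the finite generation problem of
Berenstein, Fomin and Zelevinsky in full rank, and shows that every such finitely generated algebra is Gorenstein with
rational singularities. As an application, we prove that the upper cluster algebra of a square product of two connected bipartite graphs,
with coefficients of full rank, is finitely generated exactly when one of the graphs is a Dynkin diagram.
\end{abstract}
\keywords{Upper cluster algebras, Finite generation, Log canonical singularities, Poisson algebras}
\subjclass{13F60, 14E30, 14B05}
\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic zero, and let $\wt B$ be an integer $m\times n$ matrix whose top
$n\times n$ block $B$ is skew-symmetrizable. Starting from variables $x_1,\ldots,x_m$, mutation with respect to $\wt B$ produces a
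family of coordinate systems of $k(x_1,\ldots,x_m)$, called clusters (cf. \cite{FZ}). The \emph{upper cluster algebra} $\sU(\wt B)$
consists of the rational functions which are Laurent polynomials in every cluster. It has \emph{full rank} if ${\rm rank}\,\wt B=n$.
Examples are the algebras with principal coefficients and the coordinate rings of double Bruhat cells.

Berenstein, Fomin and Zelevinsky introduced these algebras in \cite{BFZ}, where they posed the following problem (Problem 1.27):
\emph{When is an upper cluster algebra finitely generated?} They proved finite generation for coprime acyclic seeds.
Muller extended this to locally acyclic algebras in \cite{Mu}, and Benito--Muller--Rajchgot--Smith showed in \cite{BMRS} that the latter
have canonical singularities and are strongly $F$-regular in positive characteristic. With principal coefficients,
a maximal green sequence is also sufficient, by the work of Gross--Hacking--Keel--Kontsevich \cite{GHKK}.
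None of these conditions is necessary, as the Markov quiver shows (cf. \cite{MM}).
The first examples without finite generation were found by Speyer \cite{Sp} and by Gross--Hacking--Keel \cite{GHK}.
In these examples $B$ has rank two, and the failure comes from a rational surface with an anticanonical cycle.

In this article we give a condition which is both necessary and sufficient in full rank. A weight $w\in\mathbb R^m$ defines a
valuation $v_w$, whose value on a Laurent polynomial in $x_1,\ldots,x_m$ is the least weight of its monomials.
Our main result is the following.

\begin{thm}[See Theorem \ref{thm3.5}]\label{thm1.1} For an upper cluster algebra $\sU$ of full rank, the following are equivalent.
\begin{itemize}
\item[(1)] $\sU$ is a finitely generated $k$-algebra;
\item[(2)] there is no $w\neq 0$ such that $v_w\ge 0$ on $\sU$;
\item[(3)] the Newton polytope of some element of $\sU$ contains the origin in its interior.
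\end{itemize}
\end{thm}

Thus a single function certifies finite generation, and a single weight certifies its failure. The same criterion holds if some of the
frozen variables are not inverted. It also shows that in full rank finite generation by itself forces good singularities.

\begin{cor}[See Lemma \ref{lem3.3} and Corollary \ref{cor3.6}]\label{cor1.2} A finitely generated upper cluster algebra of full rank is
Gorenstein, has canonical singularities, and is of strongly $F$-regular type. In full rank, finite generation depends only on $B$.
\end{cor}

As an application, we treat the square products $\Gamma\,\square\,\Delta$, which are the quivers of the $T$-systems attached to pairs of graphs (cf. \cite{Ke}).

\begin{thm}[See Theorem \ref{thm4.2}]\label{thm1.3} Let $\Gamma$ and $\Delta$ be connected bipartite graphs, possibly with multiple edges.
An upper cluster algebra of full rank with quiver $\Gamma\,\square\,\Delta$ is finitely generated if and only if $\Gamma$ or $\Delta$
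is a Dynkin diagram of type $A$, $D$ or $E$.
\end{thm}

The rank condition cannot be removed from Theorem \ref{thm1.1} or Corollary \ref{cor1.2} (see Remarks \ref{rmk3.7}). We do not solve
the problem for matrices of smaller rank or in positive characteristic, and we do not give an algorithm which decides condition (3).

The main point is the implication $(1)\Rightarrow(2)$. Following \cite{GHK}, we view $X=\Spec(\sU)$ as a log Calabi--Yau variety.
With principal coefficients it also carries a symplectic form $\omega$ outside codimension two (cf. \cite{GSV}).
The weights with $v_w\ge0$ on $\sU$ form a convex cone $\sZ$ containing no line, whose rational rays are the log canonical places of $X$.
Suppose $\sZ\neq0$. The minimax theorem gives a ray $\xi$ of $\sZ$ on which the skew form satisfies $\omega(\xi,\sZ)\ge0$.
This inequality forces the Hamiltonian of $\xi$ to be algebraic over the function field of the center of $v_\xi$.
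Along that center, $X$ is then formally a family of cones whose Euler vector field is Hamiltonian. Restricting $\omega$ to the cone over a
complete curve gives a connection on a line bundle of positive degree, which is impossible.
The last step is an algebraic form of the Duistermaat--Heckman principle \cite{DH}. Obtaining a grading from a derivation is a classical idea
(cf. \cite{Sa}), and it is used for symplectic singularities in \cite{Ka}. The converse implication is a direct application of \cite{BCHM}.

The article is organized as follows. In Section 2 we recall some facts on valuations and prove Proposition \ref{prop2.8}, a statement
on Poisson algebras which does not mention clusters. In Section 3 we prove Theorem \ref{thm1.1} and Corollary \ref{cor1.2}.
In Section 4 we prove Theorem \ref{thm1.3}.

\section{Monomial valuations and Poisson algebras}

The goal of this section is Proposition \ref{prop2.8}, our obstruction to finite generation. We begin with the facts from birational
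geometry that are needed, for which our reference is \cite{Ko}.

Let $M=\mathbb Z^m$, let $N$ be the dual lattice, and let $K$ be the fraction field of $k[M]=k[x_1^{\pm1},\ldots,x_m^{\pm1}]$.

\begin{defn}\label{defn2.1} For $w\in N_{\mathbb R}$, the \emph{monomial valuation} $v_w$ of $K$ is given by
$$v_w\Big(\sum_a c_ax^a\Big)=\min\{\langle w,a\rangle\,|\,c_a\neq0\}.$$
For a subalgebra $R\subset k[M]$, we put
$$\sZ(R)=\{\,w\in N_{\mathbb R}\,|\,v_w(f)\ge0\ \text{ for all } f\in R\,\}.$$
\end{defn}

The set $\sZ(R)$ is the cone dual to the exponents occurring in any set of generators of $R$. Hence it is closed and convex, and it is rational
polyhedral if $R$ is finitely generated. If $x_1,\ldots,x_m\in R$, it lies in $\mathbb R^m_{\ge0}$. Put
$$\Omega=\dlog x_1\wedge\cdots\wedge\dlog x_m.$$
The next lemma is well known.

\begin{lem}\label{lem2.2} Let $E$ be a prime divisor on a normal model of $K$. Then $\ord_E(\Omega)\ge-1$, with equality if and only if
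$\ord_E$ is a monomial valuation.
\end{lem}

\begin{proof} After a change of basis of $M$, we may assume that $x_2,\ldots,x_m$ are units along $E$, and that $x_1=u\pi^r$ with a unit $u$ and a
uniformizer $\pi$. Then $\Omega$ has at most a simple pole, with residue $r\,\dlog x_2\wedge\cdots\wedge\dlog x_m|_E$. The residue is nonzero if and only
if $r\neq0$ and $x_2|_E,\ldots,x_m|_E$ are algebraically independent. This says exactly that $\ord_E$ is monomial.
\end{proof}

\begin{thm}[Theorem 1.34 and Corollary 1.38 of \cite{Ko}]\label{thm2.3} Let $X$ be a quasi-projective log canonical variety and let $S$ be a
divisor over $X$ of discrepancy $-1$. Then there is a projective birational morphism $p:Y\to X$, with reduced exceptional divisor $D$, such that
$(Y,D)$ is dlt, $K_Y+D=p^*K_X$, and $S$ is a component of $D$.
\end{thm}

The components of $D$ are normal. If $K_X$ is Cartier, then $(Y,D)$ has simple normal crossings at the generic point of every prime divisor
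$\gamma$ of $S$. Indeed, if $\gamma$ lies on a second component of $D$, this is part of the dlt condition. Otherwise $(Y,S)$ is plt there, with a
transversal cyclic quotient singularity of some order $r$, and $\gamma$ has coefficient $1-1/r$ in the different. Since $K_Y+D$ is Cartier, $r=1$.

\begin{thm}[Corollary 1.1.2 of \cite{BCHM}]\label{thm2.4} If $(Y,\Sigma)$ is a projective klt pair with rational boundary, then
$\bigoplus_{j\ge0}H^0(Y,\lfloor j(K_Y+\Sigma)\rfloor)$ is finitely generated.
\end{thm}

We now prove two lemmas on graded rings. The Euler derivation of a graded ring multiplies the elements of degree $d$ by $d$.

\begin{lem}\label{lem2.5} Let $F$ be a finitely generated field over $k$, and let $G=\bigoplus_{d\ge0}G_d$ be a normal domain, finitely generated over
$G_0=F$, with $\dim G\ge2$ and Euler derivation $\mathbf e$. Let $\eta\in(\Omega^2_{G/k})^{**}$ have degree zero, and assume that
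$\iota_{\mathbf e}\eta=\theta$ for some $\theta\in\Omega^1_{F/k}$. Then $\theta=0$.
\end{lem}

\begin{proof} The form $\eta$ is regular on the regular locus $V$ of $\Spec(G)$. The singular locus is homogeneous of codimension at least two. By cutting with
general hypersurfaces, we find a complete integral curve $C_0\subset{\rm Proj}(G)$ whose punctured cone lies in $V$.

Embed the homogeneous coordinate ring of $C_0$ as a graded ring in $F(C_0)[T]$. Homogeneous generators of $G$ are mapped to elements $f_iT^{d_i}$.
Let $C$ be the smooth projective curve whose function field is obtained by adjoining a $d_i$-th root $\varphi_i$ of each nonzero $f_i$, and let $L$ be the
line bundle generated by the $\varphi_i$ inside the function field. We get a graded homomorphism $G\to\bigoplus_dH^0(C,L^d)$ without base points. It defines a
$\mathbb G_m$-equivariant morphism
$$W:=\Spec_C\Big(\bigoplus_{d\in\mathbb Z}L^d\Big)\longrightarrow V$$
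over $C\to C_0$. A power of $L$ is the pullback of an ample line bundle, so $\deg L>0$.

Let $F'=H^0(C,\sO_C)$ and pull $\eta$ back to $W$. We use the exact sequence
$$0\to\Omega^1_{F'/k}\otimes_{F'}\sO_W\to\Omega^1_{W/k}\to\Omega^1_{W/F'}\to0.$$
The image of $\eta$ in $\Omega^2_{W/F'}$ is killed by $\iota_{\mathbf e}$. Since $W$ is a surface over $F'$ on which $\mathbf e$ has no zeros, this image is zero.
So $\eta$ has a class
$$\sum_j\theta_j\otimes\alpha_j\in\Omega^1_{F'/k}\otimes_{F'}H^0(W,\Omega^1_{W/F'}),$$
where the $\theta_j$ form a basis and the $\alpha_j$ are $\mathbb G_m$-invariant. We have $\theta=-\sum_j\alpha_j(\mathbf e)\theta_j$.
If $\theta\neq0$, some $\alpha_j(\mathbf e)$ is a nonzero element of $F'$. Then $\alpha_j/\alpha_j(\mathbf e)$ is an algebraic connection on the principal
bundle $W\to C$. In characteristic zero this forces $\deg L=0$ (cf. \cite{At}), a contradiction.
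\end{proof}

\begin{lem}\label{lem2.6} Let $(A,\mathfrak m)$ be a normal local domain essentially of finite type over $k$, and let $v$ be a $\mathbb Z$-valued valuation
centered at $\mathfrak m$. Put $I_d=\{f\in A\,|\,v(f)\ge d\}$ and $G=\bigoplus_{d\ge0}I_d/I_{d+1}$. Assume that
\begin{itemize}
\item[(1)] $G$ and $A$ have the same transcendence degree over $k$;
\item[(2)] there is a $k$-derivation $\delta$ of $A$ with $(\delta-d)I_d\subset I_{d+1}$ for all $d\ge0$.
\end{itemize}
Then $G$ is normal and finitely generated over $G_0$, and there is an isomorphism of $k$-algebras $\hat A\cong\prod_dG_d$ which takes $\delta$ to the Euler derivation.
\end{lem}

\begin{proof} The operator $\prod_{d<j}(\delta-d)$ vanishes on $A/I_j$. So $A/I_j$ is the direct sum of the eigenspaces of $\delta$, and the eigenspace for $d<j$
maps isomorphically to $G_d$. These decompositions respect products and the change of $j$. Therefore
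$$\hat G:=\prod_dG_d\cong\varprojlim A/I_j,$$
with $\delta$ acting as the Euler derivation. Since $\mathfrak m^j\subset I_j$ and $I_j/\mathfrak m^j$ has finite length, the map $\hat A\to\hat G$ is surjective.
Hence $\hat G$ is Noetherian.

The ideal $G_+\hat G$ is thus generated by finitely many homogeneous elements. Taking homogeneous components, we see that they generate the ideal $G_+$,
and so they generate $G$ over the field $G_0=A/\mathfrak m$. Consequently $\hat G$ is the completion of $G$ at $G_+$, and $\dim\hat G=\dim A$ by (1).
As $A$ is excellent and normal, $\hat A$ is a normal domain, so $\hat A\to\hat G$ is an isomorphism. It follows that $G$ is normal at $G_+$, and hence
everywhere, because its non-normal locus is homogeneous.
\end{proof}

\begin{nota}\label{nota2.7} Let $\Lambda$ be a nondegenerate skew-symmetric form on $M_{\mathbb Q}$. It defines a Poisson bracket on $K$ by
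$$\{x^a,x^{a'}\}=\Lambda(a,a')\,x^{a+a'}.$$
Let $\omega$ be the inverse $2$-form, normalized by $\iota_{\{f,\cdot\}}\omega=df$. It is a constant linear combination of the forms
$\dlog x_i\wedge\dlog x_j$, and $\omega^{m/2}$ is a nonzero constant multiple of $\Omega$. For $w\in N$, let $\partial_w$ be the derivation
$x^a\mapsto\langle w,a\rangle x^a$.
\end{nota}

\begin{prop}\label{prop2.8} Let $R$ be a finitely generated normal $k$-algebra with
$k[x_1,\ldots,x_m]\subset R\subset k[M]$, and let $X=\Spec(R)$. Assume that
\begin{itemize}
\item[(1)] $\{R,R\}\subset R$;
\item[(2)] $\omega$ is regular at every point of codimension one of $X$.
\end{itemize}
Then $\sZ(R)=0$.
\end{prop}

\begin{proof} By (1) and (2), $\omega$ is nondegenerate in codimension one. So $\Omega$ generates the canonical sheaf of $X$, and the discrepancy of a divisor $E$
over $X$ is $\ord_E(\Omega)$. By Lemma \ref{lem2.2}, $X$ is log canonical, and its divisors of discrepancy $-1$ are the $v_w$ with $w$ a primitive
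lattice vector of $\sZ=\sZ(R)$. Suppose that $\sZ\neq0$.

\emph{Step 1: choice of a valuation.} Let $\lambda:M_{\mathbb Q}\to N_{\mathbb Q}$ be the isomorphism $a\mapsto\Lambda(a,\cdot)$, and let $z_1,\ldots,z_s$ be
nonzero rational generators of $\sZ$. The matrix $c_{ij}=\langle z_j,\lambda^{-1}(z_i)\rangle$ is skew-symmetric. By the minimax theorem there are rational
numbers $q_i\ge0$, not all zero, with $\sum_iq_ic_{ij}\ge0$ for every $j$. Since $\sZ\subset\mathbb R^m_{\ge0}$, the vector $\sum q_iz_i$ is nonzero.
Let $\xi$ be the primitive lattice vector on its ray. Choose $a\in M$ and an integer $c>0$ with $\lambda(a)=c\xi$, and put $t=x^a$ and $v=v_\xi$. Then
\begin{equation}\label{2.1}
v(t)=0,\qquad \{t,\cdot\}=ct\,\partial_\xi,\qquad v_w(t)\ge0\quad\text{for all } w\in\sZ.
\end{equation}
Let $\mathfrak p\subset R$ be the center of $v$. It has height at least two, since $\Omega$ has a pole along $v$. The residue $\bar t$ of $t$ in the residue
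field $k(\xi^\perp)$ of $v$ is transcendental over $k$, since $a\neq0$.

\emph{Step 2: $\bar t$ is algebraic over the fraction field $\kappa$ of $R/\mathfrak p$.} Take $(Y,D)$ as in Theorem \ref{thm2.3}, with $\ord_S=v$.
The form $\omega$ has a logarithmic pole along $S$. By \eqref{2.1} its residue is
$$(\iota_{\partial_\xi}\omega)|_S=c^{-1}\dlog\bar t.$$
Let $\gamma$ be a prime divisor of $S$. Recall that $(Y,D)$ has simple normal crossings at its generic point.

Suppose first that $\gamma$ lies on no other component of $D$. By (2), near the generic point of $\gamma$ the form $\omega$ is a section of the locally free sheaf
$\Omega^2_Y(\log S)$ in codimension one, hence everywhere. So $\dlog\bar t$ is regular along $\gamma$, and $\ord_\gamma(\bar t)=0$.

Suppose next that $\gamma\subset S\cap S'$ for another component $S'$ of $D$. The weighted blow-up of $\gamma$, with weights $j$ on $S$ and $1$ on $S'$, has an exceptional
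divisor $E_j$ of discrepancy $-1$ over $X$. Hence $\ord_{E_j}=v_w$ for some $w\in\sZ$, and $\ord_{E_j}(t)\ge0$ by \eqref{2.1}. Since $\ord_S(t)=0$, we have
$\ord_{E_j}(t)=\ord_\gamma(\bar t)$ for large $j$.

Thus $\bar t$ has no poles on the normal variety $S$. As $S$ is proper over $X$, the function $\bar t$ is integral over $R/\mathfrak p$.

\emph{Step 3: a formal grading.} Lift the minimal polynomial of $\bar t$ over $\kappa$ to a monic polynomial $Q\in R_{\mathfrak p}[T]$.
The completion of $K$ at $v$ is $\hat K=k(\xi^\perp)((\pi))$, where $\pi$ is a monomial with $v(\pi)=1$, and $\partial_\xi=\pi\,d/d\pi$.
By Hensel's lemma, $Q$ has a root
$$h=t(1+\epsilon)\in\hat K,\qquad v(\epsilon)>0.$$
The polynomial $Q$ is irreducible over $K$, since $R_{\mathfrak p}$ is normal and the reduction of $Q$ is irreducible.
So $A=R_{\mathfrak p}[h]$ is a local ring, finite and \'etale over $R_{\mathfrak p}$. In particular it is normal of dimension at least two. The valuation $v$ is centered at
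its maximal ideal, and $h$ is a unit of $A$.

We have $v(\{f,f'\})\ge v(f)+v(f')$ on $K$, so the bracket extends to $\hat K$ with the same inequality. The ring $A$ is closed under the bracket, by (1) and because
$Q'(h)$ is a unit. Hence
$$\delta=\frac{1}{ch}\{h,\cdot\}=\partial_\xi+\frac{1}{c(1+\epsilon)}\{\epsilon,\cdot\}$$
is a derivation of $A$. The second expression shows that it satisfies condition (2) of Lemma \ref{lem2.6}. Condition (1) of that lemma holds too, because the graded ring $G$ of
$A$ lies in $k(\xi^\perp)[\pi]$ and contains $x_1,\ldots,x_m$. So $G$ is normal and finitely generated over $G_0$, and $\hat A=\prod_dG_d$ with $\delta=\mathbf e$.
Since $\delta h=0$, we have $h\in G_0$.

\emph{Step 4: the contradiction.} The module
$$\Omega^1_{A/k}\otimes_A\hat A=\varprojlim\Omega^1_{(A/\mathfrak m^j)/k}$$
depends only on the $k$-algebra $\hat A$. So it is identified with $\Omega^1_{G/k}\otimes_G\hat A$, compatibly with $d$ and with contraction by $\delta$.
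Exterior powers and double duals of finite modules commute with flat base change. By (2), $\omega$ therefore gives an element of
$$(\Omega^2_{A/k})^{**}\otimes_A\hat A=(\Omega^2_{G/k})^{**}\otimes_G\hat A=\prod_d\big((\Omega^2_{G/k})^{**}\big)_d.$$
Let $\eta$ be its component of degree zero. The identity $\iota_\delta\omega=c^{-1}\dlog h$ gives
$$\iota_{\mathbf e}\eta=c^{-1}\dlog h\in\Omega^1_{G_0/k}.$$
This is nonzero, since $h$ is transcendental over $k$. As $\dim G\ge2$, we contradict Lemma \ref{lem2.5}.
\end{proof}

\section{Upper cluster algebras of full rank}

In this section we prove the criterion for finite generation and deduce its consequences for singularities.

Let $b_1,\ldots,b_n\in M$ be the columns of $\wt B$, which we assume to be linearly independent. The variables $x_{n+1},\ldots,x_m$ are frozen. Write $[a]_+$ for the
coordinatewise maximum of $a$ and $0$. Mutation at $i\le n$ replaces $x_i$ by
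$$x_i'=P_i/x_i,\qquad P_i=x^{[b_i]_+}+x^{[-b_i]_+},$$
and changes $\wt B$ by the rule of \cite{FZ}. Let $L_0=k[M]$, and let $L_i$ be the Laurent polynomial ring of the cluster obtained by mutation at $i$. Put $T_i=\Spec(L_i)$.
Up to sign, $\Omega$ is the standard volume form of each of these tori.

\begin{thm}[\cite{FZ} and Corollary 1.9 of \cite{BFZ}]\label{thm3.1} The algebra $\sU=\sU(\wt B)$ contains all cluster variables, and
$$\sU=L_0\cap L_1\cap\cdots\cap L_n.$$
\end{thm}

In particular $\sU$ is normal, and each $L_i$ is a localization of $\sU$. Write $f\in L_0$ as $\sum_jf_jx_i^j$, with $f_j$ independent of $x_i$. Then
\begin{equation}\label{3.1}
f=\sum_jf_jP_i^j\,(x_i')^{-j},
\end{equation}
so $f\in L_i$ if and only if $(1+x^{b_i})^{-j}$ divides $f_j$ for all $j<0$. The same formula proves the following standard fact.

\begin{lem}\label{lem3.2} A valuation which is monomial in one cluster is monomial in every cluster. Its weights change under mutation by
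$$v(x_i')=\min\{v(x^{[b_i]_+}),\,v(x^{[-b_i]_+})\}-v(x_i).$$
\end{lem}

The frozen variables are units of $\sU$, so we may regard $\sZ(\sU)$ as a cone in $\mathbb R^n_{\ge0}$.

\begin{lem}\label{lem3.3} Among matrices $\wt B$ of full rank, the cone $\sZ(\sU)\subset\mathbb R^n$ and the finite generation of $\sU$ depend only on $B$.
\end{lem}

\begin{proof} Any two such matrices have a common extension by frozen rows. So it suffices to compare $\sU$ with the algebra $\sU'$ obtained by appending a block of rows $C$,
with new frozen variables $z$. Since $\wt B$ has full rank, $C=H\wt B$ for a rational matrix $H$. Let $r$ be a common denominator of its entries.

The automorphism $x^a\mapsto x^az^{Ha}$ of $L_0[z^{\pm1/r}]$ preserves the degree in each $x_i$, and takes the binomials $1+x^{b_i}$ to those of the extended matrix.
By Theorem \ref{thm3.1} and \eqref{3.1}, it induces an isomorphism
$$\sU\otimes_kk[z^{\pm1/r}]\cong\sU'\otimes_{k[z^{\pm1}]}k[z^{\pm1/r}].$$
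This isomorphism preserves $v_w$ for $w\in\mathbb R^n$, so the two cones agree. The left side is finitely generated if and only if $\sU$ is.
The right side is a finite extension of $\sU'$, so by the Artin--Tate lemma it is finitely generated if and only if $\sU'$ is.
\end{proof}

For a set $J$ of frozen indices, let $\sU_J\subset\sU$ consist of the elements in which the $x_j$ with $j\in J$ have no negative exponents. By Lemma \ref{lem3.2} this does not depend
on the cluster. It is the upper cluster algebra in which these variables are not inverted, and $\sU$ is a localization of it.

\begin{prop}\label{prop3.4} If the Newton polytope of some $g\in\sU$ contains the origin in its interior, then $\sU_J$ is finitely generated for every $J$.
\end{prop}

\begin{proof} Choose a smooth projective model $Y$ of $K$ which dominates the standard compactification $\mathbb P^m$ of each of $T_0,\ldots,T_n$. Let $\sB$ be the finite set of
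prime divisors of $Y$ which are not birational transforms of divisors in one of these tori. We may assume that the members of $\sB$ and the components of ${\rm div}(g)$ together have simple normal crossings.
Let $\sB_J\subset\sB$ consist of the transforms of the hyperplanes $x_j=0$, $j\in J$. By Theorem \ref{thm3.1}, $\sU_J$ is the ring of rational functions on $Y$ whose poles lie in $\sB\setminus\sB_J$.

The divisor $K_Y={\rm div}(\Omega)$ is supported on $\sB$. Put $k_E=\ord_E(\Omega)$ and $g_E=\ord_E(g)$. If $k_E=-1$, then $\ord_E$ is monomial by Lemma \ref{lem2.2}, and so $g_E<0$ by
assumption. For a small rational $\epsilon>0$, define $P=\sum_{E\in\sB}p_EE$ by
$$p_E=\begin{cases}0&\text{if } E\in\sB_J,\\ -\epsilon g_E/2&\text{if } E\notin\sB_J\text{ and } k_E=-1,\\ k_E+1/2&\text{if } k_E\ge0.\end{cases}$$
Then $P$ is effective with support $\sB\setminus\sB_J$. Put $\Sigma=P-K_Y+\epsilon\,{\rm div}(g)$. In the three cases above its coefficients are
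$$1+\epsilon g_E,\qquad 1+\epsilon g_E/2,\qquad 1/2+\epsilon g_E,$$
and for $E\notin\sB$ the coefficient is $\epsilon g_E\ge0$. All of them lie in $[0,1)$, so $(Y,\Sigma)$ is klt, and $K_Y+\Sigma\sim_{\mathbb Q}P$.
By Theorem \ref{thm2.4}, $\bigoplus_jH^0(Y,jrP)$ is finitely generated for sufficiently divisible $r$. Its image in $K$ is $\bigcup_jH^0(Y,jrP)=\sU_J$.
\end{proof}

\begin{thm}\label{thm3.5} Let $\sU$ have full rank and let $J$ be any set of frozen indices. The following are equivalent.
\begin{itemize}
\item[(1)] $\sU_J$ is finitely generated;
\item[(2)] $\sZ(\sU)=0$;
\item[(3)] the Newton polytope of some $g\in\sU$ contains the origin in its interior.
\end{itemize}
\end{thm}

\begin{proof} Assume (2). By compactness of the unit sphere, there are $g_1,\ldots,g_s\in\sU$ such that $\min_iv_w(g_i)<0$ for all $w\neq0$. A general linear combination $g$ of them has
$v_w(g)<0$ for all $w\neq0$, which is (3). Proposition \ref{prop3.4} gives $(3)\Rightarrow(1)$.

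Assume (1). Then $\sU$ is finitely generated. By Lemma \ref{lem3.3} we may assume that the coefficients are principal, that is, $m=2n$ and the lower block of $\wt B$ is the identity.
We check the conditions of Proposition \ref{prop2.8}, using the compatible bracket of \cite{GSV}.

Choose positive integers $d_i$ such that $(d_ib_{ij})_{i,j\le n}$ is skew-symmetric. The vectors $b_1,\ldots,b_n$ and the unit vectors $e_1,\ldots,e_n$ form a basis of $M$.
There is a unique skew-symmetric form $\Lambda$ with
$$\Lambda(b_i,a)=d_ia_i\quad(a\in M),\qquad\Lambda(e_i,e_j)=0\qquad(i,j\le n),$$
and it is nondegenerate. For $j\neq i$ we have $\{x^{b_i},x_j\}=0$. Since $x_i'$ is a monomial times $1+x^{b_i}$, the bracket $\{x_i',x_j\}$ is a constant multiple of $x_i'x_j$.
So on each $T_i$ the bracket again has the form of Notation \ref{nota2.7}, with a nondegenerate matrix. Hence each $L_i$ is closed under the bracket and $\omega$ is regular on $T_i$.
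By Theorem \ref{thm3.1}, $\{\sU,\sU\}\subset\sU$.

It remains to see that the open sets $T_0,\ldots,T_n$ contain every point $\mathfrak q$ of codimension one of $\Spec(\sU)$. As $\sU$ is Noetherian and normal, there is a rational function
with a pole along $\mathfrak q$ and along no other divisor. If $\mathfrak q$ were in no $T_i$, this function would belong to $\bigcap_iL_i=\sU$, which is absurd.
Thus Proposition \ref{prop2.8} applies, and gives (2).
\end{proof}

\begin{cor}\label{cor3.6} If $\sU$ has full rank and is finitely generated, then $X=\Spec(\sU)$ is Gorenstein with canonical, hence rational, singularities, and $\sU$ is of strongly $F$-regular type.
\end{cor}

\begin{proof} As in the last paragraph above, the tori $T_i$ cover $X$ in codimension one, so $\Omega$ generates the canonical sheaf. By Lemma \ref{lem2.2}, a divisor of negative discrepancy over $X$ would give a
nonzero element of $\sZ(\sU)$. Hence $X$ is canonical. Canonical singularities are rational by \cite{El}, so $X$ is Cohen--Macaulay and thus Gorenstein.
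Gorenstein rational singularities are of strongly $F$-regular type by \cite{Ha} and \cite{MS}.
\end{proof}

\begin{rmks}\label{rmk3.7} (1) Consider the oriented triangle with $a\ge3$ arrows on each side and no frozen variables. Its matrix has rank two. By \cite{MM}, $\sU$ is generated by $x_1,x_2,x_3$ and
$(x_1^a+x_2^a+x_3^a)/x_1x_2x_3$. So $\sU$ is finitely generated, while $(1,1,1)\in\sZ(\sU)$ and the singularities are not canonical (compare Proposition 5.4 of \cite{BMRS}). Thus full rank is needed.

(2) Cluster variables alone do not suffice to test condition (2). For $a=2$ with principal coefficients, the algebra is finitely generated by \cite{MM}, although every mutable cluster variable has degree one for the weight $(1,1,1)$.
\end{rmks}

\section{Square products and Dynkin diagrams}

We now apply Theorem \ref{thm3.5} to square products.

\begin{nota}\label{nota4.1} Let $\Gamma$ and $\Delta$ be finite connected graphs, possibly with multiple edges, with proper colorings $c$ by $\{0,1\}$. The quiver $\Gamma\,\square\,\Delta$ has the pairs $(i,j)$ as vertices, and
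$(i,j)$ has color $c(i)+c(j)$ modulo $2$. An edge $jj'$ of $\Delta$ gives an arrow between $(i,j)$ and $(i,j')$, directed from color $1$ to color $0$. An edge $ii'$ of $\Gamma$ gives an arrow between
$(i,j)$ and $(i',j)$, directed from color $0$ to color $1$. The exchange binomial at a vertex is thus the sum of a \emph{$\Delta$-term} and a \emph{$\Gamma$-term}. Up to frozen factors, these are the products of
the variables at its $\Delta$-neighbors and at its $\Gamma$-neighbors.

Let $a$ and $b$ be the largest eigenvalues of the adjacency matrices of $\Gamma$ and $\Delta$, with positive eigenvectors $\alpha$ and $\beta$. Put $\phi_{(i,j)}=\alpha_i\beta_j$.
Let $V_1$, $V_2$ be the sets of vertices with $c(i)=0$ and of color $0$, $1$ respectively. Define $V_3$, $V_4$ in the same way with $c(i)=1$.
Then $\Delta$-arrows join $V_1$ with $V_2$ and $V_3$ with $V_4$, while $\Gamma$-arrows join $V_1$ with $V_4$ and $V_2$ with $V_3$. Let $\varepsilon_l$ be the weight which equals $\phi$ on $V_l$ and is zero elsewhere.
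\end{nota}

Recall that $b<2$ if and only if $\Delta$ is a Dynkin diagram of type $A$, $D$ or $E$ (cf. \cite{Sm}).

\begin{thm}\label{thm4.2} An upper cluster algebra $\sU$ of full rank with quiver $\Gamma\,\square\,\Delta$ is finitely generated if and only if $\min\{a,b\}<2$.
\end{thm}

\begin{proof} Exchanging $\Gamma$ and $\Delta$ reverses all arrows, and $\sU(-\wt B)=\sU(\wt B)$. So we may assume $a\ge b$. By Theorem \ref{thm3.5}, the assertion follows from the three lemmas below.
\end{proof}

With principal coefficients, finite generation in the first case also follows from \cite{GHKK} and the maximal green sequences of \cite{GK}. We give a direct proof by pairing the
tropical $T$-system with a Perron--Frobenius eigenvector, a tool used for these systems in \cite{GP}.

\begin{lem}\label{lem4.3} If $b<2$, then $\sZ(\sU)=0$.
\end{lem}

\begin{proof} Mutation at all vertices of one color reverses the quiver. Alternating the colors in both directions, we obtain cluster variables $x_q(t)$, where $t\in\mathbb Z$ has the parity of the color of $q$.
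The initial ones are those with $t=0,1$. The product $x_q(t+1)x_q(t-1)$ is the sum of a $\Delta$-term and a $\Gamma$-term in the variables of time $t$.

Let $w\in\sZ(\sU)$ and put $y(t)=\sum_q\phi_q\,v_w(x_q(t))\ge0$. By Lemma \ref{lem3.2},
$$y(t+1)+y(t-1)\le b\,y(t).$$
So $y$ is concave and nonnegative on $\mathbb Z$, hence constant, and the constant is zero because $b<2$. Thus $w=0$.
\end{proof}

\begin{lem}\label{lem4.4} If $a=b\ge2$, then $\varepsilon_1+\varepsilon_2+\varepsilon_3+\varepsilon_4\in\sZ(\sU)$.
\end{lem}

\begin{proof} All initial exchange binomials are homogeneous for $\varepsilon_1+\varepsilon_3$ and for $\varepsilon_2+\varepsilon_4$, so these weights grade $\sU$. Let $f\in\sU$ be nonzero and homogeneous, of degrees $p_1$ and $p_2$.
We must show that $p_1+p_2\ge0$.

The \emph{width} of a Laurent polynomial for a weight is the difference between the largest and the least weight of its monomials. It is additive on products.
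Put $\mu_l=v_{\varepsilon_l}(f)$. The widths of $f$ for $\varepsilon_1$ and $\varepsilon_2$ are
$$W_1=p_1-\mu_1-\mu_3,\qquad W_2=p_2-\mu_2-\mu_4.$$
Expand $f=\sum_\nu f_\nu x^\nu$ in the variables of $V_1$, and choose $\nu$ with $f_\nu\neq0$ and $\langle\varepsilon_1,\nu\rangle=\mu_1$. The binomials $P_q$, $q\in V_1$, do not involve these variables, and they are pairwise
coprime by the rank condition. So $\prod_qP_q^{[-\nu_q]_+}$ divides $f_\nu$, by \eqref{3.1}. Since $P_q$ has width $b\phi_q$ for $\varepsilon_2$, we get $W_2\ge-b\mu_1$.

In the same way $W_2\ge-b\mu_3$, $W_1\ge-b\mu_2$ and $W_1\ge-b\mu_4$. Adding the four inequalities gives
$$b(p_1+p_2)\ge(b-2)(W_1+W_2)\ge0.\qedhere$$
\end{proof}

\begin{lem}\label{lem4.5} If $a>b\ge2$, then $\sZ(\sU)\neq0$.
\end{lem}

\begin{proof} Let $\rho\ge1$ satisfy $\rho+\rho^{-1}=b$, and put
$$r=a/b>1,\qquad u=\varepsilon_1+\rho^{-1}\varepsilon_2,\qquad u'=\varepsilon_3+\rho^{-1}\varepsilon_4,\qquad p=ru+u'.$$
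Fix a nonzero $f\in\sU$ and let $\Phi(s,s')=v_{su+s'u'}(f)$. We claim that
\begin{equation}\label{4.1}
\Phi(s,1)\le\Phi(r,1),\qquad\Phi(1,s)\le\Phi(1,r)\qquad\text{for all } s\le r.
\end{equation}
Taking $s=1/r$ and using homogeneity, we then get
$$\Phi(r,1)\le r\,\Phi(1,r)\le r^2\,\Phi(r,1).$$
Hence $v_p(f)=\Phi(r,1)\ge0$, and $p\in\sZ(\sU)$. By symmetry it is enough to prove the first inequality of \eqref{4.1}.

Mutate at all vertices of $V_1$, then of $V_2$, then of $V_1$, and so on, leaving $V_3$ and $V_4$ untouched. Each step reverses the subquiver on $V_1\cup V_2$, in which every vertex is a source or a sink.
After $t$ steps, denote the variables on this subquiver by $X_q(t)$ and $X_q(t+1)$, with even times for $V_1$ and odd times for $V_2$. Up to factors in the untouched variables, the exchange binomial for $X_q(t+1)X_q(t-1)$ has two terms:
the product of the $X_{q'}(t)$ over the $\Delta$-neighbors of $q$, and $1$.

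Since $rb=a$, the initial binomials at $V_1\cup V_2$ are homogeneous for $p$. This property is preserved by mutation at these vertices, so all $X_q(t)$ and all these exchange binomials are homogeneous for $p$.
Let $g$ be the component of $f$ of least $p$-degree. It is a Laurent polynomial in each of these clusters.

Let $\Psi_t(e,e')$ be the least weight of a monomial of $g$ in the $t$-th cluster, when $X_q(t)$ has weight $\phi_qe$, $X_q(t+1)$ has weight $\phi_qe'$, and the other variables have weight zero.
The function $\Psi_t$ is concave and positively homogeneous. Apply Lemma \ref{lem3.2} to the weight $p+y(0)\varepsilon_1+y(1)\varepsilon_2$. It gives
\begin{equation}\label{4.2}
\Psi_t(y(t),y(t+1))=\Psi_0(y(0),y(1))
\end{equation}
for every real sequence $y$ such that
\begin{equation}\label{4.3}
y(j+1)+y(j-1)=\min\{b\,y(j),0\}\qquad(1\le j\le t).
\end{equation}

Let $\sS$ be the plane of solutions of the linear recurrence $y(j+1)+y(j-1)=b\,y(j)$. Regard $\Psi_t$ as a function on $\sS$ by evaluating at $(y(t),y(t+1))$. Let $\zeta\in\sS$ be the solution $\zeta(j)=\rho^{-j}$.
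The monomials of $g$ occur in $f$, so
$$\Phi(s,1)\le\Phi(r,1)+(r-s)\Psi_0(-\zeta)\qquad(s\le r).$$
It remains to prove $\Psi_0(-\zeta)\le0$.

Choose a linear function $\ell\ge\Psi_0$ on $\sS$ with $\ell(-\zeta)=\Psi_0(-\zeta)$. The solutions near $-\zeta$ are negative on $[0,t+1]$, so they satisfy \eqref{4.3}. By \eqref{4.2}, $\Psi_t=\Psi_0$ near $-\zeta$.
Concavity of $\Psi_t$ now gives $\Psi_t\le\ell$ on all of $\sS$.

Let $\sigma\in\sS$ have $\sigma(0)=0$ and $\sigma(1)=1$. It is positive for $j>0$, and $\sigma(j+1)/\sigma(j)\to\rho$. Define $y^-,y^+\in\sS$ by
$$y^-(j)=-\sigma(t-1-j),\qquad y^+(j)=\sigma(t+1-j).$$
The sequence which equals $y^-$ on $[0,t]$ and equals $0$ at $t+1$ satisfies \eqref{4.3}. Its last two terms are $1$ and $0$, which are $y^+(t)$ and $y^+(t+1)$. Therefore
$$\Psi_0(y^-)=\Psi_t(y^+)\le\ell(y^+).$$
As $t\to\infty$, we have $y^-/\sigma(t-1)\to-\zeta$ and $y^+/\sigma(t-1)\to\rho^2\zeta$. Hence $\Psi_0(-\zeta)\le-\rho^2\Psi_0(-\zeta)$, that is, $\Psi_0(-\zeta)\le0$.
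\end{proof}

For example, the oriented square with multiplicities $2,3,2,3$ has a nondegenerate exchange matrix. Its upper cluster algebra without coefficients is not finitely generated, although freezing any one vertex leaves an acyclic quiver.

\end{document}
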